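\documentclass[10pt]{amsart}
\title{Vafa-Witten invariants beyond the vertical locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\VW}{\mathrm{VW}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\vd}{\mathrm{vd}}
\newcommand{\sst}{\mathrm{ss}}
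\newcommand{\RHom}{R\mathcal{H}om_\pi}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}

\newtheorem{result}{Theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
For any surface with $p_g>0$ and any rank $r$, we compute the contribution of each type of $\CC^*$-fixed pair to the (possibly semistable) refined $\mathrm{SU}(r)$ Vafa-Witten invariants, with $K$-theoretic descendents along curves and points. Laarakker proved that the vertical contribution is well defined, and expressed it in Seiberg-Witten invariants and universal series. We extend both statements to the whole fixed locus, and give all the series in terms of theta functions.
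\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Joyce-Song pairs}
Let $(S,H)$ be a smooth connected polarised complex surface, and write $K=K_S$ and $\chi=\chi(\O_S)$. We assume $p_g(S)>0$, and fix $0\neq\omega\in H^0(K)$.

Let $\gamma=(r,L,c_2)$, with $L$ a line bundle, and let $m\gg0$. Tanaka and Thomas \cite{TT} study the moduli space $\P^\perp$ of triples $(E,\phi,s)$. Here $\phi\colon E\to E\otimes K$ is a trace-free Gieseker semistable Higgs pair of rank $r$, determinant $L$ and second Chern class $c_2$. The section $s\in H^0(E(m))$ is non-zero, and lies in no proper $\phi$-invariant subsheaf with the same reduced Hilbert polynomial. The space $\P^\perp$ has a symmetric perfect obstruction theory, equivariant for the $\CC^*$ action that scales $\phi$.

\subsection{The fixed locus}
At a fixed point we have $E=E_0\oplus\dots\oplus E_{d-1}$, and $\phi$ is a sum of maps $\phi_i\colon E_{i-1}\to E_i\otimes K$. Let $\P_\lambda$ be the open and closed part of the fixed locus on which the $E_i$ have ranks $\lambda=(\lambda_0,\dots,\lambda_{d-1})$. The types $(1^r)$ and $(r)$ are called \emph{vertical} and \emph{horizontal}. We write $\bE=\sum E_it^{-i}$ for the equivariant universal sheaf. It is normalised, in rational $K$-theory, so that $\det E$ is pulled back from $S$. Projections along $S$ are denoted by $\pi$.

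\subsection{Vafa-Witten invariants}
For $N\in K^0(S)$ of rank zero, define the series of descendents
\[\Psi_N(c)=\Lambda_{-c}\big(\RHom(N,\bE-\bE\otimes Kt)^\vee\big),\]
and let $\Psi=\prod_{l=1}^n\Psi_{N_l}(c_l)$, where $n\geq0$. Put $[a]_t=(t^{a/2}-t^{-a/2})/(t^{1/2}-t^{-1/2})$. The contribution $\VW^\lambda_\gamma(\Psi)$ is \emph{well defined} if the equation
\[\chi_t\Big(\P_\lambda,\frac{\O^\vir\otimes K_\vir^{1/2}}{\Lambda_{-1}(N^\vir)^\vee}\otimes\Psi\Big)=(-1)^{\chi(E(m))-1}\,[\chi(E(m))]_t\,\VW^\lambda_\gamma(\Psi)\]
gives the same value for all $m\gg0$. The refined invariant of \cite{T} is $\sum_\lambda\VW_\gamma^\lambda(1)$, and $t=1$ gives the invariant of \cite{TT}.

Laarakker \cite{L2}, building on \cite{L1}, proved that $\VW^{(1^r)}_\gamma(1)$ is well defined, and that its generating series has the form
\[A^\chi B^{K^2}\sum_\beta\prod_i\SW(\beta^i)\prod_{i\leq j}C_{ij}^{\beta^i\beta^j}\]
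for certain universal series. The series $A$ is computed in \cite{L1}. Arbesfeld, Kool and Laarakker \cite{AKL} proved relations among the others, which determine them for $r=2$. Semistable invariants of the whole moduli space were constructed by Liu \cite{Liu}, see also \cite{KLTh}. For the horizontal contribution there are conjectures of G\"ottsche, Kool and Laarakker \cite{GK,GKL}, which extend the rank two formula of \cite{VW}.

\subsection{The universal series}\label{SecSeries}
Fix a factorisation $r=kd$ and $j\in\{0,\dots,k-1\}$. Put
\[p^{1/2}=e^{\pi\ii j/k}q^{d/2k},\qquad\eta=(-1)^{k+j+1},\]
\[\vartheta(w)=\sum_{n\in\ZZ}(-w)^np^{n(n-1)/2},\qquad\cc(w)=t^{1-d}\frac{\vartheta(w)}{\vartheta(w/t^d)}.\]
Let $G$ be the set of the $r-1$ monomials $g=e^{2\pi\ii a/k}q^{b/k}\neq1$ with $0\leq a<k$ and $0\leq b<d$, in any order. We write $b=b_g$. By Hensel's lemma, the equation
\begin{equation}\label{EqNode}
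t^{b_g}\,\cc(gu)=\cc(u)
\end{equation}
has a unique Puiseux series solution $u_g$ in $q$ with leading term
\[\frac{1-t^b}{1-t^{b-d}}\quad\text{if }b>0,\qquad\ii\,e^{-\pi\ii a/k}t^{d/2}p^{1/2}\quad\text{if }b=0.\]
Put $v_g=gu_g$. For $J\subset G$, let $u^J_g$ be $u_g$ if $g\in J$ and $v_g$ otherwise. Let $b_J=\sum_{g\in J}b_g$, $g_J=\prod_{g\in J}g$, and
\[\Omega_J=\prod_{g\in J}\Big(-g^{r-1}\Big(\frac{(-t^{1/2})^{r-1}}{u_g^k\,q^{b_g/2}}\Big)^{b_g}\Big)\prod_{g\in G}\vartheta(u^J_g)\prod_{g<h}u^J_h\,\vartheta(u^J_g/u^J_h).\]
With $\Theta=\sum q^{\sum n_i^2/2}\,t^{\sum in_i}$, summed over the $n\in\ZZ^r$ with $\sum n_i=0$, define
\begin{align*}
A&=\frac{(-1)^{k-1}p^{(k^2-1)/2}}{k\,[d]_t}\prod_{n\geq1}\frac1{(1-p^n)^{10}(1-t^dp^n)(1-t^{-d}p^n)},\\
B&=\frac{\prod_{n\geq1}(1-q^n)^r}{\Theta}\sum_{J:\ d\mid b_J}\frac{\Omega_J}{\Omega_\emptyset}\Big(\frac\eta{g_J}\Big)^{b_J/d}p^{b_J^2/2d^2},\\
C_{gg}&=\frac{\Omega_\emptyset}{\Omega_{\{g\}}},\qquad C_{gh}=\frac{\Omega_{\{g\}}\Omega_{\{h\}}}{\Omega_\emptyset\,\Omega_{\{g,h\}}}\quad(g<h).
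\end{align*}

For the descendents, define power series $w(c)$ and $Y(c)$ with constant term $1$ by $\cc(w(c))=c$ and $Y(c)/Y(c/t)=w(c)^k$. Put
\begin{align*}
\Upsilon(c)&=Y(c)\prod_{n\geq1}\frac{1-q^nw(c)^k/w(c/t^n)^k}{1-q^n},\\
\ee(w,w')&=\frac{\vartheta(t^{-d})\,w'\,\vartheta(w/w')}{\vartheta(w)\vartheta(w'/t^d)-\vartheta(w')\vartheta(w/t^d)}.
\end{align*}
Write $w_l=w(c_l)$ and $D_l=c_1(N_l)$. For classes $\xi$ and $\beta=(\beta_g)_{g\in G}$ in $H^2(S,\ZZ)$, let
\begin{multline*}
I=\prod_lw_l^{k\chi(N_l)-\xi D_l}\,\Upsilon(c_l)^{KD_l}\,\ee(w_l,w_l)^{(K-D_l)D_l/2}\prod_{l<l'}\ee(w_l,w_{l'})^{-D_lD_{l'}}\\
\times\prod_{l,g}\Big(\frac{\vartheta(u_g)}{\vartheta(u_g/w_l)}\Big)^{\beta_gD_l}\Big(\frac{\vartheta(v_g)}{\vartheta(v_g/w_l)}\Big)^{(K-\beta_g)D_l}.
\end{multline*}
In particular $I=1$ if $\Psi=1$.

\subsection{Results}
\begin{result}\label{ResultA}
Let $p_g(S)>0$. Then $\VW^\lambda_\gamma(\Psi)$ is well defined for all $\gamma$, $\lambda$ and $\Psi$. It is zero unless $\lambda=(k^d)=(k,\dots,k)$ for some factorisation $r=kd$.
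\end{result}

\begin{result}\label{ResultB}
Let $p_g(S)>0$, let $r=kd$, and let $L$ be any line bundle on $S$. Then
\begin{multline*}
\sum_{c_2}\VW^{(k^d)}_{(r,L,c_2)}(\Psi)\,q^{c_2-c_1(L)^2/2}=k\cdot\#\Pic(S)[d]\\
\times\sum_{j=0}^{k-1}A^\chi B^{K^2}\sum_\beta\eta^{K\xi}\,p^{-\xi^2/2}\prod_{g\in G}\SW(\beta_g)\,g^{\beta_g\xi}\prod_{g\leq h}C_{gh}^{\beta_g\beta_h}\cdot I.
\end{multline*}
The inner sum runs over the $\beta\in H^2(S,\ZZ)^G$ for which
\[c_1(L)+\sum_gb_g\beta_g=d\,\xi\]
has a solution $\xi\in H^2(S,\ZZ)$. If $k$, $d$ and $j$ are all even, the $j$th term is defined as follows. Replace the two elements $g=\pm p^{1/2}$ of $G$ by $e^\epsilon g$ throughout, keeping $b_g$, and let $\epsilon\to0$. The limit exists.
\end{result}

\begin{remark}
Summing over $k\mid r$ gives the complete refined $\mathrm{SU}(r)$ partition function. There is no condition on $H_1(S,\ZZ)$, on $\chi$, on minimality or on strictly semistable objects, and the answer does not depend on $H$. The main theorems of \cite{L2} follow from the case $k=1$, $\Psi=1$. The case $d=1$, $\Psi=1$ computes virtual $\chi_y$-genera of moduli of sheaves by a formula of the shape predicted in \cite{GK,GKL}. We do not compare it with the continued fractions of \cite{GKL}, nor do we discuss S-duality.
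\end{remark}

\begin{remark}
The triples $(k,d,j)$ label the degree $r$ isogenies $\CC^*/p^\ZZ\to\CC^*/q^\ZZ$, $w\mapsto w^k$. Gluing each $u_g$ to $v_g$ gives a curve with $r-1$ nodes, as in the description of massive vacua by Donagi and Witten \cite{DW}. In the \emph{exceptional case}, where $k,d,j$ are even, three nodes merge to a triple point. This is why a limit is needed.
\end{remark}

Sections~\ref{SecChains}--\ref{SecWall} prove Theorem~\ref{ResultA}. Sections~\ref{SecBlowup} and \ref{SecCurve} compute the invariants of a K3 surface blown up in a point. Sections~\ref{SecSheaves} and \ref{SecIntegrals} show that this surface, and one number on an elliptic surface, determine all other cases.

We use the following facts on Seiberg-Witten invariants for $p_g>0$ \cite{DKO,CK}. The Hilbert scheme of curves of class $\beta$ has virtual class zero unless $\beta^2=\beta K$, and then it has degree $\SW(\beta)$. The \emph{basic} classes, those with $\SW(\beta)\neq0$, are finite in number, and $\SW(K-\beta)=(-1)^\chi\SW(\beta)$. On a minimal surface of general type they are $0$ and $K$. On other minimal surfaces $K^2=0$, and they are numerically proportional to $K$. Blowing up a point, with exceptional curve $C$, replaces $\beta$ by $\beta$ and $\beta+C$, with the same invariant.

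\section{Chains}\label{SecChains}
A \emph{chain} is a sequence of torsion-free sheaves $E_0,\dots,E_{d-1}$ with maps $\phi_i\colon E_{i-1}\to E_i\otimes K$. We fix the $\ch(E_i)$ and write $\xi_i=c_1(E_i)$. Chains with $\det E\cong L$ form a derived stack, whose tangent complex is the cone on
\begin{equation}\label{EqTan}
\Big(\bigoplus\RHom(E_i,E_i)\Big)_0\xrightarrow{[\ ,\phi]}\bigoplus\RHom(E_{i-1},E_i\otimes K).
\end{equation}
By Serre duality its cohomology in degree two is dual to the space of
\[\psi=(\psi_i\colon E_i\to E_{i-1})\quad\text{with}\quad[\psi,\phi]=0.\]
Call a chain \emph{injective} if all $E_i$ have the same rank $k$ and all $\phi_i$ are injective. Then each $\psi_i$ vanishes, by induction on $i$. So the stack $\U$ of injective chains is quasi-smooth.

Put $T=-\RHom(\bE,\bE)_0$. The fixed part of $T-tT^\vee$ is the class of the tangent complex. Our integrand is
\begin{equation}\label{EqF}
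\F=\frac{\det(T^\vee)\,t^{\rk T/2}}{\Lambda_{-1}\big((T-tT^\vee)^{\mathrm{mov}}\big)^\vee}\otimes\Psi.
\end{equation}
On an Artin stack we expand it as a Laurent series in $t^{1/2}$. We only integrate complexes of weight zero for the scalar automorphisms, and we divide these out without mention. The normalisation of $\Psi$ involves powers of $(\det E_o)^{1/r}$, for a point $o\in S$. We replace each power by a combination of Adams operations on $E_o$ of the same weight, whose Chern character agrees with it up to a high degree. This changes no integral over the finitely many schemes in a given argument.

Let $B_i$ be non-zero sums of powers of $\O(H)$. A chain makes $\bigoplus E_i\otimes B_i$ a module over a fixed coherent algebra. So semistable chains for the polynomial $\sum\chi(E_i\otimes B_i(n))$ have a projective good moduli space \cite{Sim}. Moreover, Harder-Narasimhan filtrations define a $\Theta$-stratification \cite{GN,HFJ}.

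Call a subchain of an injective chain \emph{uniform} if its terms have equal rank. For positive rational weights $\sigma=(\sigma_i)$, let $\U^\sigma\subset\U$ be the locus where no uniform subchain destabilises for the polynomial $\sum\sigma_i\chi(E_i(n))$. Put $\U^\sst=\U^{(1,\dots,1)}$. A saturated uniform subchain $F$ satisfies
\begin{equation}\label{EqBound}
0\leq\deg(F_i\otimes K)-\deg F_{i-1}\leq\deg(E_i\otimes K)-\deg E_{i-1}.
\end{equation}
Hence the chains that are slope semistable for some $\sigma$ form a bounded family. Scale $\sigma$ to be integral and take $B_i=\O(-i\delta H)^{\oplus\sigma_i}$ with $\delta\gg0$. On a bounded family, non-uniform subchains then have very small slope. So the uniform Harder-Narasimhan filtrations define a $\Theta$-stratification. Also, $\U^\sigma$ is open and closed under S-equivalence in the stack of $B$-semistable chains, so it has a quasi-projective good moduli space.

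This space is proper. Indeed, the map $\rho$ sending an injective chain to $E_{d-1}$ is an iterated Quot scheme. So $\U$ satisfies the existence part of the valuative criterion, and Langton's argument \cite[Theorem 6.5]{AHH} applies.

Over $\U^\sst$, let $V_i=\pi_*E_i(m)$. Let $\P_i\subset\PP(V_i)$ be the locus of sections lying in no proper uniform subchain with the same reduced polynomial. By the Hilbert-Mumford criterion this is the semistable locus of $\O(1)$, relative to the good moduli space. Its points have only scalar automorphisms, so $\P_i$ is a projective scheme.

On $\PP(V_i)$ put $T'=\sum_lV_l(1)t^{i-l}-1$ and
\[\mathcal G_i=\det(T'^\vee)\,t^{\rk T'/2}\big/\Lambda_{-1}(T'-T_{\PP(V_i)/\U}-tT'^\vee)^\vee.\]
The only factor of $\mathcal G_i$ from a fixed weight is $\Lambda_{-1}(V_{i-1}(1))$, for $i>0$. Localisation on the bundle $\PP(\bigoplus V_lt^{-l})$ gives
\begin{equation}\label{EqQuantum}
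\sum_i(\PP(V_i)\to\U^\sst)_*\,\mathcal G_i=(-1)^{\chi(E(m))-1}[\chi(E(m))]_t.
\end{equation}

\section{Stability}
Given $\lambda$, choose generic $h_i\in\CC$ subject to $\sum\lambda_ih_i=0$, and let $h$ act on $E_i$ by $h_i$. Let $\D$ be the locus of chains for which $[\psi,\phi]=\omega h$ has a solution $\psi=(\psi_i\colon E_i\to E_{i-1})$.

\begin{lemma}\label{LemD}
A chain in $\D$ is injective. Each $\psi_i\phi_i$ is a fixed non-zero multiple of $\omega$, so $\psi_i$ is unique and injective.
\end{lemma}
\begin{proof}
At the generic point of $S$, the chain is a sum of representations supported on intervals $[a,b]$. The trace of $[\psi,\phi]$ on such a summand is zero, so $h_a+\dots+h_b=0$. As $h$ is generic, $\lambda$ is proportional to the indicator function of each interval that occurs. This proves injectivity. By induction, $\psi_i\phi_i=(h_0+\dots+h_{i-1})\omega$.
\end{proof}

\begin{lemma}\label{LemCheb}
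For a chain in $\D$, semistability of the Higgs pair can be tested on uniform subchains. So can Joyce-Song stability of a section of $E_0(m)$.
\end{lemma}
\begin{proof}
The maximal destabilising subsheaf is graded. So is the smallest subsheaf of the same reduced polynomial containing the section. It therefore suffices to consider saturated subchains $F$.

Use $\psi$ to write $E_0\supset E_1\supset\cdots$. Then $F_i=E_i\cap W_i$ for subspaces $W_0\subset W_1\subset\cdots$ of the generic fibre. Let $P_i(W)$ be the Hilbert polynomial of $E_i\cap W$. For $i<l$, the sheaf $(E_i\cap W_i)/(E_l\cap W_i)$ embeds in $(E_i\cap W_l)/(E_l\cap W_l)$. So $P_i(W_i)+P_l(W_l)\leq P_i(W_l)+P_l(W_i)$, and summing gives
\[d\cdot P(F)\leq\sum_lP(E\cap W_l).\]
The subchains $E\cap W_l$ are uniform, and their ranks add up to $d\rk F$. This proves the first claim. If $F$ is proper, contains the section and has the reduced polynomial of $E$, then the same follows for $E\cap W_0$.
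\end{proof}

\begin{proposition}\label{PropCosection}
The virtual class of $\P_\lambda$ vanishes unless $\lambda=(k^d)$. In that case the chains with given $\ch(E_i)$ contribute $\sum_i\chi(\P_i,\F\otimes\mathcal G_i)$.
\end{proposition}
\begin{proof}
The section of a fixed pair lies in a single $E_i(m)$. This splits $\P_\lambda$ into open and closed parts $\P_{\lambda,i}$. The deformation $(E,\phi+\varepsilon\omega h,s)$ is a vector field of weight one along $\P_\lambda$. The obstruction sheaf of $\P^\perp$ is $\Omega_{\P^\perp}\otimes t$, so we obtain a cosection of its fixed part. It vanishes only where $\omega h=[\psi,\phi]$ and $\psi(s)=0$ for some $\psi$, which we may take homogeneous. By Lemma~\ref{LemD} this forces $\lambda=(k^d)$ and $i=0$. All other parts have virtual class zero \cite{KL}.

The scheme $\P_{\lambda,0}$ is open in the bundle $\PP(V_0)$ over the derived stack of all $m$-regular chains. This is quasi-smooth along $\P_{\lambda,0}$: a $\psi$ commuting with $\phi$ kills $s$, so it is zero by stability. The virtual tangent bundle of $\P^\perp$ restricts to $(T+T')-t(T+T')^\vee$, see \cite[Proposition 6.8]{TT} and \cite[Section 6]{L2}. By Siebert's formula \cite{Sie}, the two virtual classes on $\P_{\lambda,0}$ agree. By virtual Riemann-Roch \cite{FG}, its contribution is $\chi(\P_{\lambda,0},\F\otimes\mathcal G_0)$.

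Now map the obstruction sheaf of \eqref{EqTan} to $\bigoplus\Ext^2(E_i,E_i)$, and pair with $\omega h$. By Serre duality this cosection vanishes exactly on $\D$. By Lemma~\ref{LemCheb}, the two open substacks $\P_{\lambda,0}$ and $\P_0$ of $\PP(V_0)$ have the same part over $\D$. Their virtual classes are thus push-forwards of the same localised class \cite{KL}, and we may replace $\P_{\lambda,0}$ by $\P_0$.

For $i>0$, the class $[\P_i]^\vir$ is also supported over $\D$. There $\psi(s)$ is a nowhere zero section of $V_{i-1}(1)$. Hence $\chi(\P_i,\F\otimes\mathcal G_i)=0$.
\end{proof}

\begin{remark}
The first cosection, and its use to discard types $\lambda$, are due to Thomas \cite{T}. That cosections control stability was observed for $k=1$ in \cite{L2}.
\end{remark}

\section{Wall-crossing}\label{SecWall}
We use Halpern-Leistner's non-abelian localisation theorem \cite{HL}. Let $\mathfrak X$ be a quasi-smooth derived stack of finite type with affine diagonal. Suppose it has a $\Theta$-stratification whose centres $\mathfrak Z_\alpha$, including the semistable locus, have proper good moduli spaces. Then for every perfect complex $\mathcal G$,
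\begin{equation}\label{EqHL}
\chi(\mathfrak X,\mathcal G)=\sum_\alpha\chi\big(\mathfrak Z_\alpha,\mathcal G/\Lambda_{-1}\mathcal N_\alpha^\vee\big).
\end{equation}
Here $\mathcal N_\alpha$ is the virtual normal bundle, and the quotient is expanded in the direction of the weights of the functions on the stratum. Karpov and Moreira \cite{KM} derive wall-crossing formulas in this way. The next lemma is a version of the vanishing for $p_g>0$ in \cite{M,J}.

\begin{lemma}\label{LemVanish}
Let a centre $\mathfrak Z$ parametrise direct sums with fixed total determinant. Suppose that for two of the summands, the trace map from the obstruction space to $H^2(\O_S)$ is everywhere onto. Then $\mathfrak Z$ contributes zero to \eqref{EqHL}.
\end{lemma}
\begin{proof}
The derived Picard stack is the product of its truncation and $\operatorname{Spec}\Lambda$, where $\Lambda$ is the exterior algebra on $H^2(\O_S)^\vee$, placed in degree $-1$ (cf.\ \cite{STV}). The determinant of one of the two summands gives a map $\mathfrak Z\to\operatorname{Spec}\Lambda$. By hypothesis its fibre $\mathfrak Z_0$ is quasi-smooth, so $\O_{\mathfrak Z_0}$ is bounded. Filtering $\Lambda$ by degree gives $[\O_{\mathfrak Z}]=\sum_i(-1)^i\binom{p_g}i[\O_{\mathfrak Z_0}]=0$.
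\end{proof}

The trace is onto for any injective chain, since its composite with $H^2(\O_S)\cdot\mathrm{id}$ is multiplication by the rank.

\begin{proof}[Proof of Theorem~\ref{ResultA}]
Apply \eqref{EqHL} to the GIT stratification of $\PP(V_i)$. The unstable centres lie over direct sums of at least two injective chains. So Lemma~\ref{LemVanish} gives
\begin{equation}\label{EqJS}
\chi(\P_i,\mathcal G)=\chi(\PP(V_i),\mathcal G).
\end{equation}
By Proposition~\ref{PropCosection} and \eqref{EqQuantum}, we find $\VW^{(k^d)}_\gamma(\Psi)=\sum\chi(\U^\sst,\F)$. The sum is over the finitely many $\ch(E_i)$ for which $\D$ meets $\U^\sst$. It does not involve $m$.
\end{proof}

Let $\DD$ be the polynomial ring in the classes $\ch_a(E_i\otimes(\det E_i)^{-1/k})$, $a\geq2$. A \emph{tautological class} is a polynomial in the classes $\int_S\alpha P$, with $P\in\DD$ and $\alpha\in H^*(S)$ algebraic. Using Adams operations, such a class is, up to any given degree, a linear combination of Chern characters of weight zero complexes built from the $E_i$.

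On $\D$ the divisor of $\det\phi_i$ is contained in that of $\omega^k$, so it is locally constant. In our integrals we may therefore replace $\ch_1(E_i)$ by $\xi_i$. Then $\ch\F$ is tautological.

Let $\M^\sst$ be the stack of semistable sheaves of type $(k,L,c_2)$, that is, $\U^\sst$ for $d=1$. Its virtual dimension is $\vd=2kc_2-(k-1)c_1(L)^2-(k^2-1)\chi$. Define
\[\langle\Phi\rangle=\frac1{\rk V_0}\int_{[\P_0]^\vir}\Phi\cdot e(T_{\PP(V_0)/\M^\sst}).\]
By \eqref{EqJS} and Riemann-Roch, $\chi(\M^\sst,\mathcal G)=\langle\ch\mathcal G\cdot\td T_{\M}\rangle$. The same formula holds on $\U^\sst$.

\begin{proposition}\label{PropQuot}
We have
\[\VW_\gamma^{(k^d)}(\Psi)=\#\Pic^0(S)[d]\sum_{\ch(E_i)}\big\langle\rho_*(\ch\F\cdot\td T_\U)\big\rangle.\]
Here $\det E_{d-1}$ is any fixed line bundle of class $\xi_{d-1}$, and $\rho_*$ is the virtual push-forward along the iterated Quot scheme.
\end{proposition}
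\begin{proof}
Tensoring by $\Pic^0(S)$ gives the stacks with fixed $\det E$ and with fixed $\det E_{d-1}$ a common finite \'etale cover. Its degrees over them are $k^{b_1(S)}$ and $r^{b_1(S)}$. So we may fix $\det E_{d-1}$, at the cost of the factor $d^{b_1(S)}=\#\Pic^0(S)[d]$.

Let $\sigma^0$ lie on the segment from $(1,\dots,1)$ to $(0,\dots,0,1)$. By \eqref{EqBound}, for $\sigma$ near $\sigma^0$ the $\sigma^0$-slope semistable locus contains $\U^\sigma$ and is a union of $\sigma$-strata. By Lemma~\ref{LemVanish}, it has the same $\chi(\F)$ as $\U^\sigma$. So $\chi(\U^\sigma,\F)$ is constant. At the endpoint it equals $\chi(\M^\mu,R\rho_*\F)$, where $\M^\mu$ is the stack of slope semistable sheaves. The complex $R\rho_*\F$ is perfect, as $\rho$ is proper and quasi-smooth. Lemma~\ref{LemVanish} now lets us pass from $\M^\mu$ to $\M^\sst$.
\end{proof}

We also need a form of Mochizuki's formula \cite{M}. Let $k\geq2$ and $\xi=c_1(L)$. Put $E'=\mathcal I(\beta)e^{-a}$, with $\mathcal I$ the universal ideal sheaf of $S^{[n]}$. Let $E''$ be the normalised universal sheaf of type $(k-1,L(-\beta),c_2-n-\beta(\xi-\beta))$, tensored by $e^{a/(k-1)}$. For tautological $\Phi$, put
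\begin{equation}\label{EqMoc}
\mathsf w=\sum_{\beta,n}\SW(\beta)\Big\langle\int_{S^{[n]}}\frac{\Phi(E'\oplus E'')\,e(\O(\beta)^{[n]})}{e(\mathcal N)}\Big\rangle\Big|_{a=1},
\end{equation}
where $\mathcal N=R\pi_*E''e^a-\RHom(E',E'')-\RHom(E'',E')$.

\begin{proposition}\label{PropMoc}
There is a constant $\kappa'\neq0$, depending only on $k$, with the following property. Suppose that $\xi H>kKH$, and that $\Phi$ has degree $\delta<\vd+\chi(E)$. Then $\kappa'\mathsf w=\langle\Phi\rangle$ if $\vd=\delta$, and $\mathsf w=0$ if $\vd<\delta$.
\end{proposition}
\begin{proof}
Consider non-zero maps $s\colon\O\to E$ up to scale. The map $\Hom(E,K)\to\Hom(E,E\otimes K)$ given by $s$ is injective. Its image meets $H^0(K)\cdot\mathrm{id}$ only if $E$ has rank one and $K-c_1(E)$ is effective. By Serre duality these pairs form a quasi-smooth stack, and outside that case the trace is onto.

Give a subobject $\O\to F$ the slope $(\delta'+\deg F)/(1+\rk F)$, and $0\to F$ the slope of $F$. For rational $\delta'$ this comes from one of the stabilities of Section~\ref{SecChains}. At $\delta'=\xi H/k$ the slope semistable pairs form $\PP(R\pi_*E)$ over $\M^\mu$. This is a virtual projective bundle, since $H^2(E)=0$. For $\delta'\gg0$ there are no semistable pairs, and there are finitely many walls in between.

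At each wall, apply \eqref{EqHL} to the slope semistable stack, with the stratifications from both sides. By Lemma~\ref{LemVanish}, an unstable centre contributes only if it consists of a rank one pair $\O\to I_Z(\beta)$ with $\beta H\leq KH$ and one semistable sheaf. Each such $\beta$ occurs at exactly one wall $\delta'>\xi H/k$. The rank one pairs are cut out by the tautological section of $\O(\beta)^{[n]}$, on the product of $S^{[n]}$ and the Hilbert scheme of curves. The normal bundle of the centre is $\mathcal N$. The two expansions of $1/\Lambda_{-1}\mathcal N^\vee$ differ by a residue, which Riemann-Roch turns into a constant times $\Res_{a=0}$.

So for $i\geq0$, the pairing of $\Phi$ with the push-forward of $c_1(\O(1))^i$ to $\M^\sst$ is $\kappa'$ times the residue of $a^i$ times the sum in \eqref{EqMoc}. That sum is homogeneous in $a$, of degree $\delta-\vd-\chi(E)$. Take $i=\chi(E)-1+\vd-\delta$. The push-forward is then $1$ if $\vd=\delta$, and $0$ if $\vd<\delta$.
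\end{proof}

\begin{lemma}\label{LemEGL}
Let $\alpha$ be a collection of even cohomology classes on $Q\times S$, for some space $Q$. Let $f$ be a combination, with formal coefficients, of monomials in $\alpha$ and the $\ch_a(\mathcal I)$. Then in $H^*(Q)$
\[\sum_nq^n\int_{S^{[n]}}e^{\int_Sf}=e^{\int_Sf'}.\]
Here $f'$ is a universal power series in $q$ and the coefficients of $f$, whose coefficients are polynomials in $\alpha$, $K$ and $c_2(S)$. This remains true with a factor $e(\O(\beta)^{[n]})$, if $\beta$ is among the $\alpha$.
\end{lemma}
\begin{proof}
By the recursion of \cite{EGL}, each coefficient of the logarithm of the left side is a universal polynomial in integrals over $S$ of monomials in $\alpha,K,c_2(S)$. This holds for disconnected surfaces too, and the logarithm is additive in disjoint unions. Evaluating on disjoint copies of $S$ shows that it equals its linear part.
\end{proof}

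\section{Blowing up a K3 surface}\label{SecBlowup}
In this section and the next, $S$ is a K3 surface and $\gcd(k,\xi H)=1$. Let $\hat S$ be the blow-up of a point, with exceptional curve $C=K_{\hat S}$, polarised by $H-\varepsilon C$. We consider chains with $\xi_i=\xi-\ell_iC$, and put $\ell=\sum\ell_i$. Write
\[\Psi_m=\Psi_{\O_C(-m-1)},\qquad\mathsf Y(c)=\Lambda_{-c}(\bE_o^\vee),\qquad\HH(c)=\mathsf Y(c)/\mathsf Y(c/t).\]
Then $\HH=\Psi_{\O_o}$, and so $\Psi_0=\HH^m\Psi_m$. Let
\[x=(-t^{-1/2})^{r-1}q^{1/2}z,\qquad\theta(x)=\sum_{n\in\ZZ}x^nq^{n(n-1)/2},\qquad\Delta=\det(c_l^{-a}),\]
where determinants are indexed by $1\leq l\leq n$ and $0\leq a<n$. For $n>r$, the symbol $\prod_{i=n}^{r-1}$ means $1/\prod_{i=r}^{n-1}$.

Let $\Z_S[\,\cdot\,]$ be the sum of $q^{-\ch_2(E)}\chi(\U^\sst,\F)$ over the types with all $\xi_i=\xi$, with the indicated insertion in place of $\Psi$. Define $\Z_{\hat S}$ in the same way, summing also over the $\ell_i$ with weight $z^{-\ell}$.

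\begin{proposition}\label{PropBlowup}
The series $\Z_{\hat S}[\prod_l\Psi_0(c_l)]$ equals
\[\prod_{i=n}^{r-1}\frac{\theta(xt^i)}{\prod_{m\geq1}(1-q^m)}\cdot\Z_S\Bigg[\frac{\det\big(c_l^{-a}\theta(xt^a\HH(c_l))\big)}{\Delta\prod_l\mathsf Y(c_l)\prod_{m\geq1}\big(1-q^m\HH(c_l)/\HH(c_l/t^m)\big)}\Bigg].\]
\end{proposition}

\begin{remark}
We use the walls of Nakajima and Yoshioka \cite{NY}. For $d=1$ and $n=0$, compare the blow-up formula of \cite{KLTa}.
\end{remark}

\begin{proof}
Consider sheaves on $\hat S$ that are torsion-free and slope stable away from $C$. Such an $E$ is \emph{$m$-stable} if $\Hom(\O_C(-m),E)=0=\Hom(E,\O_C(-m-1))$. We need the following facts from \cite{NY}. The $m$-stable sheaves have projective moduli spaces, and for $m\gg0$ they are the stable sheaves on $\hat S$. Twisting by $\O(C)$ raises $m$ by one. A $0$-stable sheaf has $c_1\cdot C\geq0$, with equality exactly for pull-backs of stable sheaves on $S$. Finally, if $\Hom(E,\O_C(-m-1))=0=\Hom(\O_C(-m),E')$, then no non-zero map $E\to E'$ has torsion image.

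Let $\U_m$ parametrise chains of $m$-stable sheaves with all $\phi_i\neq0$. Let $\Z_m(x)$ be its generating series, with insertion $\Delta\prod\Psi_m(c_l)$. All identities below hold with a further insertion of any function of $\bE_o$, so we treat $\mathsf Y$ and $\HH$ as scalars.

\emph{Step 1: one wall.} We pass from $\U_0$ to $\U_1$ one sheaf at a time. At the $i$th wall $E_0,\dots,E_{i-1}$ are $1$-stable, $E_{i+1},\dots,E_{d-1}$ are $0$-stable, and
\[\Hom(\O_C,E_i)=0=\Hom(E_i,\O_C(-2)).\]
By the last fact above, all $\phi_l$ are generic isomorphisms, and any $\psi$ commuting with $\phi$ is zero. So the stack at the wall is quasi-smooth. The spaces on its two sides are projective over products of moduli of sheaves.

The evaluation $\O_C(-1)\otimes\Hom(\O_C(-1),E_i)\to E_i$ is injective, since its image has no sections. Its cokernel is $1$-stable, since $\O_C(-1)$ is rigid. Dually, $E_i$ has a canonical quotient $\O_C(-1)^{\oplus\nu}$ with $0$-stable kernel. Both filtrations extend uniquely to the chain, because
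\[\Hom(\O_C(-1),E_{i+1}(C))=0=\Hom(E_{i-1},\O_C(-2)).\]
This gives two $\Theta$-stratifications. Their centres are the spaces on one side of the wall, times $B\mathrm{GL}_\nu$.

On a centre, $\bE$ is replaced by $\bE+\O_C(-1)\otimes\sum_{a=1}^\nu X_a$, where the $t^iX_a$ are the weights of $\mathrm{GL}_\nu$. This adds
\[-\sum_a\Big(\RHom(\O_C(-1),\bE)X_a^{-1}+\RHom(\O_C,\bE)^\vee X_a\Big)-\sum_{a,b}X_a/X_b\]
to $T$. Each added class $W$ contributes $(-t^{-1/2})^{\rk W}\Lambda_{-t}W^\vee/\Lambda_{-1}W^\vee$, with the usual omission of the zero weights in Weyl's integration formula. Also $\Psi_0(c)$ is multiplied by $\prod_a(X_a-c)/(X_a-c/t)$, and $z^{-\ell}q^{-\ch_2}$ by $(zq^{1/2})^\nu$. By Cauchy's determinant, the sum over $\nu$ multiplies the integrand by
\begin{equation}\label{EqFred}
\sum_\nu\frac1{\nu!}\oint\det\Big(\frac{\kappa(X_a)}{1-tX_a/X_b}\Big)\prod_a\frac{dX_a}{2\pi\ii X_a},\quad\kappa(X)=x\frac{\Psi_0(X)}{\Psi_0(tX)}\prod_l\frac{X-c_l}{X-c_l/t}.
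\end{equation}
Here $|t|<1$, and the $c_l$ are very small. The circle of integration lies just inside $|X|=|t|^{-i}$ on the $0$-stable side, and just outside it on the $1$-stable side.

\emph{Step 2: all $d$ walls.} Apart from the $c_l/t$, the function $\kappa$ can have poles only at $t^{-i}$, $-1\leq i\leq d$. So the outer circle of one wall serves as the inner circle of the next, and the $d$ identities telescope. On $\U_0$ there is no pole at $t$, since $-\RHom(\O_C,E_0)$ is a vector bundle. On $\U_1$ there is none at $t^{-d}$, since $-\RHom(\O_C(-1),E_{d-1})$ is one. Thus $\U_0$, with \eqref{EqFred} on a small circle, gives the same series as $\U_1$, with \eqref{EqFred} on a large circle.

Now \eqref{EqFred} is the Fredholm determinant $\det(1+\mathcal K)$, where $\mathcal Kf=[\kappa(X)f(tX)]_{\geq0}$ acts on power series in $X$. On the large circle $\mathcal K$ is triangular and $\kappa(\infty)=xt^r$. The determinant is $\prod_{i\geq r}(1+xt^i)$.

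On the small circle, $\mathcal K$ preserves the functions $\Psi_0(X)\prod_l(X-c_l)\,f(X)$. It acts on them by $f(X)\mapsto xt^nf(tX)$, which contributes $\prod_{i\geq n}(1+xt^i)$. The quotient is the space of values at the $c_l$. Let $L_l$ be the Lagrange interpolation polynomials for these points. Taking residues at the $c_l/t$, we see that $\mathcal K$ acts on the quotient by a matrix conjugate to
\[xt^{n-1}L_{l'}(c_l/t)\,\Psi_0(c_l/t)/\Psi_0(c_l).\]
Let $\mathsf T_l$ substitute $c_l/t$ for $c_l$. Then the determinant on the quotient acts on $\Delta\prod\Psi_0(c_l)$ as $\prod_l(1+x\mathsf T_l)$.

Twisting by $\O(C)$ gives $\Z_{m+1}(x)=\prod_{i=0}^{r-1}(xt^i)\,\Z_m(qx)$. Altogether,
\[\prod_l\HH(c_l)\prod_{i=0}^{r-1}(xt^i)\,\Z_0(qx)=\prod_{i=n}^{r-1}(1+xt^i)\prod_l(1+x\mathsf T_l)\,\Z_0(x).\]

\emph{Step 3: the solution.} The series $\Z_0$ is a power series in $1/x$ with constant term $\Z_S[\Delta/\prod\mathsf Y(c_l)]$. The equation determines its other coefficients recursively, since $q^{-i}\prod\HH(c_l)$ minus a multiple of $\prod\mathsf T_l$ is $q$-adically invertible for $i>0$. Define $\varphi_0=1$ and
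\[\varphi_i(c)=\varphi_{i-1}(c)+\big(q\HH(c)/\HH(c/t)\big)^i\varphi_i(c/t).\]
Then $f(x,c)=\mathsf Y(c)^{-1}\sum_{i\geq0}q^{i(i+1)/2}(x\HH(c))^{-i}\varphi_i(c)$ satisfies
\[x\HH(c)f(qx,c)=f(x,c)+xf(x,c/t).\]
Therefore
\[\Z_0(x)=\prod_{i=n}^{r-1}\prod_{m\geq1}\Big(1+\frac{q^m}{xt^i}\Big)\cdot\Z_S\big[\det(c_l^{-a}f(xt^a,c_l))\big].\]

We want the $q$-adic limit of $\Delta^{-1}\prod\HH(c_l)^m\Z_m$ as $m\to\infty$. Unwinding the recursion writes $\varphi_i$ as a sum over partitions with parts at most $i$. So $\varphi_i$ tends to
\[\varphi_\infty=\prod_{m\geq1}\big(1-q^m\HH(c)/\HH(c/t^m)\big)^{-1}.\]
It follows that $(x\HH)^mq^{m(m-1)/2}f(q^mx,c)$ tends to $\theta(x\HH)\varphi_\infty/\mathsf Y$. The Jacobi triple product takes care of the remaining factors.
\end{proof}

\section{The spectral curve}\label{SecCurve}
\begin{lemma}\label{LemK3}
For any function $\Phi$ of $\mathsf Y$, we have $\Z_S[\Phi]=k\sum_jA^2p^{-\xi^2/2}\,\Phi|_{\mathsf Y=Y}$.
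\end{lemma}
\begin{proof}
As $\omega$ has no zeros, the $\phi_i$ are isomorphisms on $\D$. So only the types with all $\ch(E_i)$ equal contribute. For these, $\U^\sst$ is a smooth moduli space $M$ of stable rank $k$ sheaves $V$. If $\dim M=2\nu$, then $-\ch_2(E)=\frac dk(\nu+k^2-1-\xi^2/2)$, and $\nu\equiv1+\xi^2/2$ mod $k$. Since $T_M$ is self-dual,
\[T-tT^\vee=(T_M-2)\Big(\sum_{i=0}^{d-1}t^{-i}-\sum_{i=1}^dt^i\Big)+2(1-t).\]
Hence $\F=[d]_t^{-2}\,t^{-d\nu}\Lambda_{-t^d}\Omega_M\otimes\Phi$.

By Markman's theorem, in the form of \cite[Section 2]{O}, integrals of descendents and Chern classes on $M$ depend only on $\nu$ and on the Mukai pairings between the inserted classes and the Mukai vector. We may therefore replace $(M,\ch V_o)$ by $(S^{[\nu]},k\ch\mathcal I_o)$. For $\nu=1$ this is \cite[Section 2.4]{O}. The average over $j$ imposes the congruence on $\nu$. So for $\Phi=1$ the lemma is the formula for the $\chi_y$-genera of Hilbert schemes \cite{GS}. By Lemma~\ref{LemEGL}, insertions at a point act on the sum over $\nu$ as scalars.

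It remains to find the scalar $\HH(c)$. First let $r=1$, and take $n=2$ in Proposition~\ref{PropBlowup}. The left side has no pole at $xt=-1$, so the determinant vanishes there. This says that $\cc(\HH(c))/c$ is a constant $1+O(q)$. The genus class has even degree, so the odd $\ch_a(\mathcal I_o)$ act as zero. This gives $\HH(t/c)=t/\HH(c)$. Since also $\cc(t/w)=t/\cc(w)$, the constant has square $1$, and hence equals $1$.

In general, $\HH(c)$ is the $k$th power of the rank one function with parameters $(p,t^d)$, evaluated at $ct^{d-1}$. This is $w(c)^k$.
\end{proof}

\begin{lemma}\label{LemNodes}
We have $\prod_gu_g=(-1)^{k(d-1)}t^{d(r-1)/2}p^{(k-1)/2}$. Outside the exceptional case, the $2r-2$ points $u_g,v_g$ are distinct in $\CC^*/p^\ZZ$. In the exceptional case, the pairs $\{u_g,v_g\}$ for $g=-1,\pm p^{1/2}$ are the sides of a triangle with vertices $P=-t^{d/2}$ and $\pm p^{1/2}P$. There are no other coincidences.
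\end{lemma}
\begin{proof}
Modulo $p^\ZZ$, the set $G\cup\{1\}$ is a group. Let $g^*$ be the inverse of $g$. Since $\cc(pw)=t^{-d}\cc(w)$, gluing $u$ to $gu$ whenever \eqref{EqNode} holds is an equivalence relation. The function $\cc(gu)/\cc(u)$ is elliptic of order two. So the solutions of \eqref{EqNode} are $u_g$ and $v_{g^*}$, whose leading terms show that they are distinct. Hence the $\{u_g,v_g\}$ are distinct, and are all the glued pairs.

The symmetry $w\mapsto t^d/w$ gives $u_gu_{g^*}=t^d$ if $b_g>0$, and $u_gu_{g^*}=pt^d$ if $b_g=0$. This gives $\prod u_g$ up to sign. The sign is read off from the leading terms.

A coincidence produces three points glued to each other. Put $\tau=t^{d/2}$. By the leading terms, one of them is $u=-\tau+\cdots$. The other two, $\tau p^{1/2}y$ and $\tau p^{1/2}y'$, form a pair with $b=0$. Let $1+\varrho$ be the value of $t^{d-1}\cc$ at these two. Expanding $\vartheta$, we find modulo $p$
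\[\varrho=-p^{1/2}(\tau-\tau^{-1})(y-y^{-1}),\quad-yy'=1+\frac{\tau^2+1}{\tau^2-1}\varrho,\quad\frac{u^2}{\tau^2}=1+2\frac{\tau+1}{\tau-1}\varrho.\]
But $yy'\tau^2/u^2$ is a product of two elements of $G$ divided by $p$, hence a root of unity. So $\varrho=O(p)$, and $y$ has leading term $\pm1$. Thus $-1$ and $\pm p^{1/2}$ lie in $G$, which means that $k,d,j$ are even. Conversely, in that case these three elements satisfy $g=g^*$, and the formula for $u_gu_{g^*}$ gives the triangle.
\end{proof}

For $J\subset G$ and $\nu\in\ZZ$, put $\psi_{J,\nu}(w)=w^\nu\prod_g\vartheta(u^J_g/w)/\vartheta(u^J_g)$, and
\[\Sigma_n=\sum_{J,\nu}\Omega_J\,z^{d\nu-b_J}(\eta/g_J)^\nu p^{\nu^2/2}\prod_{l=1}^n\psi_{J,\nu}(w_l).\]
The next proposition is Theorem~\ref{ResultB} for $\hat S$, with all $N_l=\O_C(-1)$.

\begin{proposition}\label{PropSoliton}
With the limit convention in the exceptional case,
\[\Z_{\hat S}\Big[\prod_l\Psi_0(c_l)\Big]=k\sum_jA^2p^{-\xi^2/2}\,\frac{\prod_{l<l'}\ee(w_l,w_{l'})}{\prod_l\Upsilon(c_l)}\,\frac{\Sigma_n}{B\,\Omega_\emptyset}.\]
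\end{proposition}
\begin{proof}
By Lemma~\ref{LemK3}, we fix $j$ and substitute $\HH(c_l)=w_l^k$ in Proposition~\ref{PropBlowup}. We may take $t$ generic and $q$ small. Assume first that the case is not exceptional.

Let $\mathcal L_n$ be the space of meromorphic functions on $\CC^*$ with
\[f(pw)=(xw^k)^{-d}q^{-d(d-1)/2}f(w),\]
which are holomorphic outside $p^\ZZ$ and have order at least $1-n$ at $1$. It has dimension $n+r-1$. By the theta analogue of Vandermonde's formula, the determinant of a basis at points $y_1,\dots,y_{n+r-1}$ is proportional to
\begin{equation}\label{EqFrob}
\vartheta\Big((-1)^rx^dq^{d(d-1)/2}\prod y_i\Big)\prod_{i<i'}y_{i'}\vartheta(y_i/y_{i'})\prod_i\vartheta(y_i)^{1-n}.
\end{equation}
The functions $s_a=\cc(w)^{-a}\theta(xt^aw^k)$, $0\leq a<n$, lie in $\mathcal L_n$. By \eqref{EqNode} they satisfy the $r-1$ conditions
\begin{equation}\label{EqGlue}
f(v_g)=(xu_g^k)^{-b_g}q^{-b_g(b_g-1)/2}f(u_g).
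\end{equation}
For large $n$ these conditions are independent. For generic $x$ the $s_a$ have distinct orders at $1$, so they are a basis of the solutions. Hence $\det(s_a(w_l))$ is proportional to the determinant of the conditions \eqref{EqGlue} together with the evaluations at the $w_l$.

Expand this by choosing $u_g$ or $v_g$ in each condition, as for soliton solutions, and apply \eqref{EqFrob}. By Lemma~\ref{LemNodes}, the argument of the first factor is $-\eta z^dp^{r-1/2}g_J^{-1}\prod w_l$. Shift the summation index of that theta series by $r-1$. We obtain the stated formula, with some function $b(z)$ in place of $B\,\Omega_\emptyset$. Setting $c_n=0$ shows that it holds for all $n$, with the same $b(z)$. For $n=0$ it reads
\[\Sigma_0=b(z)\prod_{i=0}^{r-1}\theta(xt^i)\Big/\prod_{m\geq1}(1-q^m)^r.\]

Both $\Sigma_0$ and the product are multiplied by $z^{-r}q^{-r/2}$ under $z\mapsto qz$. Up to a monomial, $\Sigma_0$ is the determinant of \eqref{EqGlue} on $\mathcal L_0$. Suppose $xt^i=-1$, with $0\leq i<r$. Then $s_0,\dots,s_i$ have order at least $1-i$ at $1$. They are independent, as evaluation at the points $gw$ gives a Vandermonde matrix. So a non-zero combination lies in $\mathcal L_0$, and $\Sigma_0=0$. Thus $b(z)$ is holomorphic and $q$-periodic, hence constant. The coefficient of $z^0$ gives $b=B\,\Omega_\emptyset$.

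In the exceptional case, use the perturbed points in \eqref{EqGlue}. Perturb the multiplier of $\mathcal L_n$ so that the argument of the first factor keeps the above form. Near $P$, put
\[F_0=f,\qquad F_\pm(w)=(xw^k)^{d/2}q^{d(d-2)/8}f(\pm p^{1/2}w).\]
Let $m_0$ and $m_\pm$ be the values of $d\log\cc/d\log w$ at $P$ and $\pm p^{1/2}P$. Their leading terms are $(\tau-1)/(\tau+1)$ and $\pm2p^{1/2}(\tau-\tau^{-1})$, so they are distinct and non-zero. The two perturbed points $u_\pm$ satisfy
\begin{equation}\label{EqMove}
\log(u_\pm/P)=\epsilon m_\pm/(m_0-m_\pm)+O(\epsilon^2).
\end{equation}
The three conditions on the triangle are $F_\pm(e^\epsilon u_\pm)=e^{r\epsilon/2}F_0(u_\pm)$ and $F_+(P)=F_-(P)$. Their alternating sum, divided by $\epsilon$, tends to a non-zero multiple of
\[(m_0-m_-)F_+'(P)+(m_+-m_0)F_-'(P)+(m_--m_+)F_0'(P).\]
This vanishes for $f=s_a$, since then $F'_*(P)$ is the same affine function of $m_*$ for $*=0,\pm$. So $\Sigma_n/\epsilon$ tends to the determinant for $r-1$ independent conditions that the $s_a$ satisfy.

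For the two ways of choosing three distinct vertices, $J$ contains exactly one of $\pm p^{1/2}$. For the other six, $\Omega_J=O(\epsilon)$. Hence the limit of $\Sigma_0/\epsilon$ is again multiplied by $z^{-r}q^{-r/2}$ under $z\mapsto qz$. The argument above applies to it.
\end{proof}

We describe a linear functional $\tau$ on a polynomial ring by the formal series $\tau(e^f)$, with $f$ a general linear form in the variables. Characters correspond to exponentials of linear functions of $f$. A \emph{Gaussian} is the exponential of a quadratic form in $f$. The \emph{rank} of $\tau$ is that of the pairing $\tau(xy)$. Its \emph{points} are the points of the quotient algebra by the kernel of this pairing.

\begin{corollary}\label{CorRank}
\textup{i)} View the coefficient of $z^m$ in the $j$th term of Proposition~\ref{PropSoliton} as a functional on polynomials in the coefficients of $\log\Psi_0(c)$. It is a Gaussian times a functional of rank $\#\{(J,\nu):d\nu-b_J=m\}$. Up to a common factor, its points are the $\psi_{J,\nu}$. They are simple, except that in the exceptional case the two choices of three distinct vertices give a double point.

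\textup{ii)} Let $d=1$ and $\ell=0$. For a polynomial $\Phi$ in the classes $\int_CP$, $P\in\DD$, homogeneous of degree $2\nu$, let $\tau(\Phi)$ be its integral over a moduli space on $\hat S$ of dimension $2\nu$. Put $\tau=0$ in odd degree. Restricted to the variables $\int_C\ch_a$, the functional $\tau$ is a Gaussian times a combination of $2^{k-1}$ distinct characters, with non-zero coefficients.
\end{corollary}
\begin{proof}
i) The Gaussian comes from the factors $\ee(w_l,w_{l'})$. The divisor of $\psi_{J,\nu}$ is $\sum_gu^J_g$, so outside the exceptional case Lemma~\ref{LemNodes} suffices. In the exceptional case, \eqref{EqMove} shows that the six other $\Omega_J$ vanish to order exactly one, as does $B\,\Omega_\emptyset$. The two remaining terms have simple poles in $\epsilon$, which cancel. Their characters differ to first order, so their sum tends to a functional of rank two.

ii) Take $j=0$, put $1-c_l=p^{1/2}/y_l$, multiply by $\prod(1-c_l)^k$ and let $p\to0$. On the left only the terms of top degree in $\Psi_0$ survive. Up to $(t^{1/2}-t^{-1/2})^{2\nu}$, they are integrals of products of the Chern polynomials of $\RHom(\O_C(-1),E)$ in the $y_l$. These involve the $\int_C\ch_a$ and insertions at a point, and the latter are scalars.

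On the right, $\tilde w=w/p^{1/2}$ and $\tilde u^J_g=u^J_g/p^{1/2}$ have limits, and so does $\ee$. The function $\psi_{J,0}$ tends to $\prod_g(1-\tilde u^J_g/\tilde w)$, and these limits are distinct. All $\Omega_J$ have the same order in $p$. The leading coefficient of their sum is proportional to $\det(\sin(\pi ab/k))_{0<a,b<k}\neq0$. So the $\Omega_J/B\,\Omega_\emptyset$ have non-zero limits. The case $n=1$ shows that the remaining common factor converges as well.
\end{proof}

\section{Sheaves}\label{SecSheaves}
Let $f=f_0+f_1+f_2$, where $f_i\in H^{2i}(S)\otimes\DD$ is a combination of algebraic classes with formal coefficients. The coefficients of $e^{\int_Sf}$ span the tautological classes. A \emph{multiplicative theory} with classes $\beta_1,\dots,\beta_m$, over a given field, is a rule
\begin{multline}\label{EqMult}
Z(S,\xi;e^{\int f})=\kappa\,A^\chi\sum_\beta\prod_i\SW(\beta_i)\prod_{\alpha\leq\alpha'}C_{\alpha\alpha'}^{\alpha\cdot\alpha'}\\
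\times\exp\Big(\sum_\alpha\lambda_\alpha(\alpha\cdot f_1)+Q(f_1\cdot f_1)+\mu\big(\textstyle\int f_2\big)\Big).
\end{multline}
Here $\alpha,\alpha'$ run over $K,\xi,\beta_1,\dots,\beta_m$, and we omit $K\beta_i$, which equals $\beta_i^2$. The constant $\kappa$ lies in $\CC^*$. The coefficients $A$ and $C_{\alpha\alpha'}$ are invertible power series in $f_0$. The $\lambda_\alpha$ and $\mu$ are linear forms on $\DD$ and $Q$ is a symmetric bilinear form, with values in power series in $f_0$. None of these depend on $(S,\xi)$.

This shape is preserved by formal substitutions $f\mapsto f'$ as in Lemma~\ref{LemEGL}, and by weighting classes by their degree. To \emph{relabel} a theory is to permute the $\beta_i$ and replace some of them by $K-\beta_i$, changing the sign of $A$ each time. This does not change its values.

\begin{theorem}\label{TheSheaves}
For each $k$ there is a multiplicative theory $Z_k$ over $\CC$, with $k-1$ classes, which has the following property. Let $p_g(S)>0$, let $\xi=c_1(L)$, and let $\Phi$ be tautological of degree $\delta$. Put
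\[n(\delta)=\big(\delta+(k-1)\xi^2+(k^2-1)\chi\big)/2k.\]
If $n(\delta)\in\ZZ$, then $\langle\Phi\rangle=Z_k(S,\xi;\Phi)$ for the type $(k,L,n(\delta))$. If $kn(\delta)\notin\ZZ$, then $Z_k(S,\xi;\Phi)=0$.
\end{theorem}

\begin{remark}
We will move the residue in Mochizuki's formula to another point of a rational curve. This idea is due to G\"ottsche, Nakajima and Yoshioka \cite{GNY}, who carried it out in rank two using explicit formulas. Here we get rationality from the vanishing in Proposition~\ref{PropMoc}.
\end{remark}

\begin{lemma}\label{LemProny}
Let $\oo$ be a valuation ring of an algebraically closed field $\FF$. Let $\tau=\sum_{i=1}^Mb_i\chi_i$ be a combination of $\FF$-valued characters of a commutative $\oo$-algebra. Suppose that $\tau$ takes values in $\oo$, and that its reduction $\bar\tau$ has rank at least $M$. Then the $\chi_i$ and the $1/b_i$ are $\oo$-valued, and the $\bar\chi_i$ list the points of $\bar\tau$ with multiplicity. At a simple point, $b_i$ is a unit and reduces to the coefficient of $\bar\chi_i$ in $\bar\tau$. At a multiple point, $1/b_i$ reduces to zero.
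\end{lemma}
\begin{proof}
Choose $x_1,\dots,x_M$ such that $\det\tau(x_ax_b)$ is a unit. The image of the algebra in $\FF^M$ is then the free $\oo$-module on the $x_a$. So the $\chi_i$ are integral, and reducing characteristic polynomials gives the multiplicities. Let $x^a$ be the dual basis and $e=\sum x_ax^a$. Then $\tau(ex)$ is the trace of $x$. Hence $\chi_i(e)=1/b_i$, and $\bar e$ is invertible exactly at the simple points.
\end{proof}

\begin{lemma}\label{LemCube}
In a torsion-free abelian group, the multiset of the sums $\lambda_0+\sum_{i\in J}\lambda_i$, for $J\subset\{1,\dots,m\}$, determines $\lambda_1,\dots,\lambda_m$ up to order and signs.
\end{lemma}
\begin{proof}
Order the group and make all $\lambda_i\geq0$. The smallest is the difference of the two smallest sums. Divide $\prod(1+e^{\lambda_i})$ by the corresponding factor and repeat.
\end{proof}

Let $S_2$ and $S_3$ be elliptic surfaces over $\PP^1$ with $\chi=2$ and $\chi=3$. We take them with a section $\Gamma$ and irreducible fibres $F$. Choose the K3 surface $S_2$ to have a divisor class $R\neq0$ orthogonal to $\Gamma$ and $F$. On these surfaces, for $\xi F=1$ and a suitable polarisation, the moduli space of stable sheaves is empty if $\vd<0$ and a reduced point if $\vd=0$ \cite{B}.

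The \emph{test data} are $S_2$ and $S_3$ with $\xi=\Gamma+NF$, and $\hat S_2$ with $\xi=\Gamma+NF+\nu C$, always with $f_1\cdot F=0$. For these, $N$ enters \eqref{EqMult} only through the factor $C_{\xi\xi}^{2N}$.

\begin{proof}[Proof of Theorem~\ref{TheSheaves}]
The case $k=1$ follows from Lemma~\ref{LemEGL}. Let $k\geq2$ and assume the theorem for $k-1$.

In $\kappa'\mathsf w$, replace $\langle\ \rangle$ by $Z_{k-1}$, applied to every homogeneous part of the integrand. Let $n''$ be the value of $n(\delta)$, in rank $k-1$, for such a part, and give that part the weight $s^{n''+n+\beta(\xi-\beta)}$. This defines
\[W(S,\xi;\Phi)\in\CC(\!(s^{1/(k-1)})\!).\]
Let $\FF$ be an algebraic closure of this field. The class $1/e(\mathcal N)$ is a product of constants raised to ranks and of a class $\exp\int_S(\cdots)$ of positive degree. The ranks are linear in $n$, $n''$, $\chi$ and the intersection numbers. So by Lemma~\ref{LemEGL}, $W$ is a multiplicative theory over $\FF$ with $k-1$ classes. For $c_2\in\ZZ$, the coefficient of $s^{c_2}$ in $W$ is $\kappa'\mathsf w$.

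\emph{Step 1: a coordinate.} On test data, $W=W_0V^N$, where $V=C_{\xi\xi}^2$. At $f=0$, the series $V$ has order $(k-2)/(k-1)$ in $s$. Put
\[x=s/V,\qquad y=s/x^k,\]
so that $x$ and $1/y$ are uniformisers. With $a=(k-1)N-kc_2$ and $b=N-c_2$, the coefficient of $s^{c_2}$ in $W$ is
\begin{equation}\label{EqRes}
\frac1{k-1}\Res_{y=\infty}W_0\,x^ay^b\,\frac{ds}s.
\end{equation}
The pair $(a,b)$ runs over $\ZZ^2$. Up to additive constants, $\vd=-2a$ and $\chi(E)=b$.

Take $S_2$ and $\Phi=1$. By Proposition~\ref{PropMoc}, \eqref{EqRes} vanishes if $\vd<0$ and $b>2a+\mathrm{const}$. So for $a\gg0$, the form $W_0x^ads/s$ lies in $\CC[y^{\pm1}]dy$, with a pole of order at most $2a+\mathrm{const}$ at $0$. Hence $x$ is a Laurent polynomial in $y$. It has a pole of order at most two at $0$, and a simple zero at $\infty$.

For $\vd=0$, \eqref{EqRes} equals $1$ for all $b\gg0$. The form therefore has a pole at $y=1$, which one more factor $x$ removes. Thus, up to non-zero constants,
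\[x=(y-1)/y^2,\qquad s=(y-1)^k/y^{2k-1}.\]

\emph{Step 2: rationality on test data.} Work over an Artinian quotient of the ring of coefficients of $f$, and define $x(f)$ and $y(f)$ from $V(f)$. Again \eqref{EqRes} vanishes for $b\gg a\gg0$. So $W_0(f)x(f)^ads/s$ is $dy(f)$ times a Laurent polynomial in $y(f)$. On $S_2$ the series $W_0(f)$ is invertible. Hence $x(f)$ and $s$ are rational functions of $y(f)$. By Hensel's lemma, the coefficients of $y(f)$ lie in $\CC(y)$. It follows that all values of $W$ on test data lie in $\CC(y)$.

\emph{Step 3: regularity on test data.} For $\Phi$ of degree $\delta$, write $W(\Phi)=P(N)V(0)^N$. Here $P$ is a polynomial over $\CC(y)$, and \eqref{EqRes} holds with $W_0=P(kb-a)$. Define $a_0\in\frac12\ZZ$ by $\delta-\vd=2(a-a_0)$.

Let $a>a_0$ and $b\gg0$. The residues at $0$ and $\infty$ vanish. The residue at $y_0\in\CC^*$ is $y_0^b$ times a polynomial in $b$, so each of these vanishes separately. For $y_0\neq1$ it is also an exponential polynomial in $a$, so it vanishes for all $a$. At $y_0=1$, suppose that $P$ had a pole of order $a>a_0$. For that $a$, the residue would be a non-zero multiple of the leading coefficient of $P$. So the pole order is at most $a_0$.

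Let $\oo\subset\FF$ be a valuation ring over the point $y=1$. We have shown that the multiplicative theory
\[\widetilde W(\Phi)=-\tfrac k{k-1}\,s^{-n(\delta)}W(\Phi)\]
is $\oo$-valued on test data. By the residue theorem for $a=a_0$, it reduces to $\langle\Phi\rangle$ when $n(\delta)\in\ZZ$ and $N\gg0$. It reduces to zero when $kn(\delta)\notin\ZZ$, since its order at $y=1$ is then not an integer.

\emph{Step 4: the coefficients.} We claim that all coefficients of $\widetilde W$ lie in $\oo[\![f_0]\!]$, with $A$ and the $C_{\alpha\alpha'}$ units. Note that $y$ is a unit, and that the value on $S_2$ at $\Phi=1$ is a unit. Taking $f_1$ in the span of $F$ and $R$ on $S_2$ then proves the claim for $A$, $C_{\xi\xi}$, $\lambda_\xi$, $Q$ and $\mu$.

On $\hat S_2$, take $\nu=0$ and $f\in C\otimes\DD$, and remove the Gaussian given by $Q$. We get a combination of $2^{k-1}$ characters, indexed by $J=\{i:\beta_i=C\}$. The reduction of $\widetilde W$ depends on $N$ through the powers of a $k$th root of unity. So by Step 3, it is a constant times the functional of Corollary~\ref{CorRank} ii), with the classes weighted by their degree. Two non-zero functionals of finite rank cannot differ by a non-trivial Gaussian. Hence Lemma~\ref{LemProny} applies: the characters are integral with distinct reductions, and their coefficients are units.

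Choose a direction in $C\otimes\DD$ that separates the reductions. Consider the map from the coefficients and exponents to the first $2^k$ derivatives in that direction. Its Jacobian is a confluent Vandermonde determinant times units. By Hensel's lemma, each of the $2^{k-1}$ summands is an integral unit for general $f$, and is determined by the sum. Changing $\nu$ shifts all characters by the same multiple of $\lambda_\xi$. So the summands are integral for all $\nu\in\ZZ$, which forces the $C_{K\xi}$ and $C_{\xi\beta_i}$ to be units. Ratios of summands give the remaining coefficients, and the claim follows.

With Lemma~\ref{LemCube}, the same argument shows that the values on $S_2$ and $\hat S_2$ determine the coefficients of $W$, for given $\kappa$. They do so up to relabelling, a common sign of $C_{\xi\xi}$ and $C_{K\xi}$, and the sign of $A$. The first sign is harmless, as $\xi^2\equiv K\xi$ mod $2$. The second is fixed by the non-zero value on $S_3$.

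Apply this to the conjugates of $W$ under $\operatorname{Aut}(\FF/\CC(y))$. By Step 2 they have the same test values. Hence \emph{all} values of $W$ lie in $\CC(y)$, and its coefficients are algebraic over $\CC(y)$. Define $Z_k$ as the reduction of $\widetilde W$. It vanishes for $kn(\delta)\notin\ZZ$, as in Step 3.

\emph{Step 5: any surface.} Suppose that $n(\delta)\in\ZZ$. Replace $\xi$ by $\xi+2kmH$, with $m\gg0$; this does not change $\langle\Phi\rangle$. Consider the rational forms
\[\omega_i=\widetilde W(\Phi)\,s^i\,ds/s,\qquad0\leq i\leq\varepsilon m^2,\]
for a small fixed $\varepsilon>0$. The function $\widetilde W(\Phi)$ is $y^{2kH^2m^2}$ times a finite sum of $m$th powers of fixed algebraic functions, with coefficients polynomial in $m$. So $\omega_i$ is regular at $y=0$. Its poles in $\CC^*\setminus\{1\}$ lie in a fixed finite set and have order $O(m)$. The sum of the residues at these poles thus satisfies a linear recurrence in $i$ of order $O(m)$, with non-zero roots.

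For $i>0$ this sum is zero. Indeed, $\omega_i$ is regular at $1$ by Step 4, and has no residue at $\infty$ by Proposition~\ref{PropMoc}. By the recurrence, the sum is zero for $i=0$ too. The residue theorem for $\omega_0$ now gives $\langle\Phi\rangle=Z_k(S,\xi+2kmH;\Phi)$. The right side is an exponential polynomial in $m$, because $y$ reduces to $1$. It is constant for $m\gg0$, so the equality holds for $m=0$.
\end{proof}

\section{The integrals}\label{SecIntegrals}
We return to chains, and fix $r=kd$. Consider rules that assign a value to $(S,\xi_0,\dots,\xi_{d-1};\Phi)$ whenever $\xi_{d-1}$ is ample. Ampleness can always be arranged by a twist.

A \emph{$k$-fold theory} is a sum of $k$ expressions \eqref{EqMult}, with $\xi=\xi_0$ and $r-1$ classes $\beta_g$. We attach integers $b_g$ to these as in Section~\ref{SecSeries}, and restrict the sum over $\beta$ by
\begin{equation}\label{EqRestrict}
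\sum_{b_g=d-i}\beta_g=\xi_{i-1}-\xi_i,\qquad0<i<d.
\end{equation}
The constant $\kappa$ of each term is fixed to be $1/k$ times that of $Z_k$.

A rule with values in a $\CC$-algebra is a \emph{limit theory} if its values satisfy every polynomial relation that holds for all $k$-fold theories. This property passes to images under ring homomorphisms. It also passes through any operation that preserves $k$-fold theories, provided the new values are formal series whose coefficients are finite linear combinations of the old values. Indeed, a relation among the new values is, coefficient by coefficient, a relation among the old ones.

\begin{proposition}\label{PropLimit}
The rule $\sum\prod_iq_i^{-\ch_2(E_i)}\langle\rho_*\Phi\rangle$, summed over the $\ch_2(E_i)$, is a limit theory.
\end{proposition}
\begin{proof}
The exponents are bounded below, by boundedness. For $d=1$, Theorem~\ref{TheSheaves} gives the $k$-fold theory
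\[\frac1k\sum_{p^k=q_0}q_0^{-\xi^2/2}p^{kn(\delta)}Z_k(\Phi).\]
We use induction on $d$. We must compute the push-forward along the Quot scheme of subsheaves $E_0\subset E$ of full rank, for a family $E=E_1\otimes K$. It commutes with base change, so we may take the base smooth and projective.

Put $D=m\xi_{d-1}$ with $m\gg0$, and pull back to the vector bundle of maps $\O(-D)^{k-1}\to E$. Remove the maps that drop rank along a curve. Such a map drops rank at a point of each of any number of fixed general ample curves. For large $m$ the values at these points are independent. So the codimension of the removed locus tends to infinity with $m$, and pull-back is injective on the cohomology of the base.

What remains is an extension of a rank one torsion-free sheaf by $\O(-D)^{k-1}$. Deform it to the direct sum, and localise for the torus that scales the $k$ summands, with weights $a_1,\dots,a_k$. The fixed loci are products of Quot schemes of rank one sheaves. These are the nested Hilbert schemes of inclusions $I'(-\beta')\subset I$. By \cite{GT}, their virtual classes are given, for our integrands, by
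\[\SW(\beta')\,c_{n+n'}\big(R\pi_*\O(\beta')-\RHom(\mathcal I',\mathcal I(\beta'))\big)\quad\text{on }S^{[n']}\times S^{[n]}.\]
The higher Chern classes of this complex vanish \cite{CO,GT}. So we may use its Euler class with an auxiliary weight $a_0$, and recover the answer by setting first $a_0=0$ and then $a_1=\dots=a_k=0$.

Keep the $a_i$ generic, and apply Lemma~\ref{LemEGL} to the $k$ factors $S^{[n']}$. We obtain a sum over $k$ new classes $\beta=K-\beta'$, subject to \eqref{EqRestrict}. The effect on the old theory is a substitution $f\mapsto f'$, a rescaling of $q_1$, and multiplication by constants raised to $\chi$ and to intersection numbers. Weight the part of degree $\delta$ by a further variable, which we set to $1$ at the end. The operation is then of the kind allowed above. So for each $m$ we get a limit theory over an algebraic closure of $\CC(a_0,\dots,a_k)$.

Given a polynomial relation and an order in $q_1,\dots,q_{d-1}$, only finitely many bases are involved. For $m\gg0$ we can therefore specialise the $a_i$ to zero up to that order, and we get the true values. Hence these satisfy the relation.
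\end{proof}

\begin{proof}[Proof of Theorem~\ref{ResultB}]
Both sides of the theorem transform in the same way when $E$ is tensored by a line bundle. So we may assume that all $\xi_{d-1}$ that occur are as ample as we like.

Let $\KK$ be the field of Puiseux series in $q$ over an algebraic closure of $\CC(t)$. The class $\ch\F\cdot\td T_\U$ is a product of functions of $t$ raised to ranks, and of a class $\exp\int_S(\cdots)$. Insert it in Proposition~\ref{PropLimit} and put all $q_i=q$. The generating series of the brackets in Proposition~\ref{PropQuot} is then a limit theory with values in $\KK$.

The coefficients of $k$-fold theories are independent variables, some of them inverted. By Chevalley's extension theorem, our series is therefore the reduction of a $k$-fold theory $\sum_jZ_j$ over a valued field, with valuation ring $\oo\supset\KK$ and residue field $\KK$. Only the values of this sum are known to lie in $\oo$. The insertion $\Psi$ enters each term as
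\[\exp\Big(\sum_l\Big(\chi(N_l)\mu(c_l)+\sum_\alpha\lambda_\alpha(c_l)\,\alpha D_l\Big)+\frac12\sum_{l,l'}Q(c_l,c_{l'})D_lD_{l'}\Big).\]
We compare $Z_j$ with the $j$th term of the theorem, which we call the \emph{explicit} theory. Let $A'$ be the coefficient of $Z_j$ that is raised to $\chi$.

\emph{Step 1: the K3 surface.} On $S_2$, with all $\xi_i=\Gamma+NF$, each $Z_j$ is a character in $N$. By Lemma~\ref{LemK3}, their sum reduces to a combination of the $k$ distinct characters $p^{-N}$. By Lemma~\ref{LemProny} we can number the $Z_j$ so that $C_{\xi\xi}^2$ reduces to $1/p$ and $\kappa A'^2$ to $kA^2$.

By Vandermonde's determinant in $N$, each $Z_j$ is then $\oo$-valued on test data. This remains true with $\Gamma$ replaced by $e\Gamma$, for $e\equiv1$ mod $k$. In particular $Q$, $\lambda_\xi$ and $\mu$ are integral, and $\mu$ reduces to $k\log w$.

\emph{Step 2: the blow-up.} Fix $j$ and $m\ll0$, and take $N\gg e\gg|m|$, so that the classes involved are ample. On $\hat S_2$, sum $Z_j$ over the $\ell_i$ with $-\ell=m$, and remove the Gaussian. View the result as a functional $\tau$ on polynomials in the $\ell_i$ and the coefficients of $\log\Psi_0(c)$. It is a combination of characters indexed by the $(J,\nu)$ with $d\nu-b_J=m$. By \eqref{EqRestrict}, these satisfy
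\[\ell_i(J,\nu)=-\nu+\#\{g\in J:b_g\geq d-i\}.\]
The reduction $\bar\tau$ has finite rank. So Proposition~\ref{PropSoliton} shows that $Q$ reduces to $-\log\ee$. By Corollary~\ref{CorRank} i) and Lemma~\ref{LemProny}, there is a permutation $(J,\nu)\mapsto(J',\nu')$ such that the character $(J,\nu)$ reduces, on $\Psi_0$, to the explicit character $(J',\nu')$.

We claim that this permutation preserves the $\ell_i$. On any moduli space, $d\log\Psi_0(c)$ is rational in $c$. Its residue is $\ell_0$ at $c=t$, and $\ell_i-\ell_{i-1}-k$ at $c=t^{1-i}$ for $0<i<d$. Evaluation at a point of $\bar\tau$ has the form $\bar\tau(\Pi\,\cdot\,)$ for some polynomial $\Pi$. Restoring the Gaussian adds only terms $d_c\log\ee$. These have no residues, because $\ee=1+O(p)$ has rational coefficients. So the residues of a character, taken coefficientwise in $q$, compute its $\ell_i$.

Now the leading term of $\psi_{J',\nu'}/\psi_{\emptyset,0}$ is
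\[\Big(\frac{1-ct^{d-1}}{1-c/t}\Big)^{\nu'}\prod_{g\in J'}\frac{1-ct^{d-1-b_g}}{1-ct^{d-1}},\]
and the higher terms contribute no residues. It follows that $\ell_i(J,\nu)-\ell_i(J',\nu')$ does not depend on $(J,\nu)$. Summing over all $(J,\nu)$ shows that it is zero, which proves the claim.

In particular $\nu'=\nu$. Fix $\nu$, let $m$ vary, and apply Lemma~\ref{LemCube} to the characters, including their coordinates $\ell_i$. These coordinates show that the $b_g$ are preserved, and that no sign changes if $b_g>0$. After relabelling $Z_j$, we may thus assume that $J'=J$. Then all $\lambda_\alpha$ are integral and reduce to their explicit values.

Put $c_J=C_{KK}\prod_{g\leq h\in J}C_{\beta_g\beta_h}$. Up to the K3 factor, the coefficient of the character $(J,\nu)$ is
\[c_J^{-1}\,C_{\xi\xi}^{-\nu^2}\Big(C_{K\xi}\prod_{g\in J}C_{\xi\beta_g}\Big)^{-\nu}.\]
At simple points it is a unit, and reduces to the explicit coefficient. For each $g$ there are two simple points whose sets $J$ differ only in $g$. Varying $\nu$, we see that $C_{\xi\xi}C_{K\xi}$, all $C_{\xi\beta_g}$, and the $c_J$ of simple points reduce to their explicit values. At a double point $c_J$ reduces to zero, by Lemma~\ref{LemProny}. This is also the limit of the explicit value $B\,\Omega_\emptyset/\Omega_J$.

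\emph{Step 3: any surface.} Let $S$ be minimal. The factor of \eqref{EqMult} involving only $K$ and the $\beta_g$ is $1$ unless $S$ is of general type. In that case it is $c_J^{K^2}$, with $J=\{g:\beta_g=K\}$ and $K^2>0$. So $Z_j(S)/\kappa A'^\chi$ is a polynomial in the $c_J$, with coefficients built from quantities that we have matched.

For arbitrary $S$, the sum with fixed total $c_1$ factors. There is one factor for the minimal model, and for each blow-up a Gaussian times a value of a functional $\tau$ from Step 2. Each factor is integral and reduces to the corresponding explicit factor. In the exceptional case it reduces to the limit of that factor, so the limit exists.

Hence $Z_j$ reduces to $\varsigma_j^{\chi-2}$ times the explicit theory, where $\varsigma_j$ is the reduction of $A'/A$. It is a complex number, since $\varsigma_j^2=k/\kappa$.

\emph{Step 4: the constant.} Take $S_3$, where $K=F$, with all $\xi_i=\xi=\Gamma+NF$ and $\Psi=1$. Only the $\beta_g$ with $b_g=0$ can be non-zero, and $\prod_{a=1}^{k-1}(1-e^{2\pi\ii a/k})=k$. So the reduction of $\sum_jZ_j$ begins with
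\begin{equation}\label{EqLead}
\frac1k\sum_j\varsigma_j(-1)^j\,[d]_t^{-3}\,p^{(3(k^2-1)-\xi^2)/2}.
\end{equation}

On the geometric side, all $E_i$ are stable on the generic fibre, so each has $\vd\geq0$. The power of $q$ in \eqref{EqLead} occurs exactly when $\vd=0$ is possible. Then all $E_i$ equal one sheaf $V$, with $\RHom(V,V)_0=0$. The space of chains is $|K|^{d-1}$, and its virtual class has degree $\SW(K)^{d-1}=(-1)^{d-1}$. At a point,
\[T-tT^\vee=3\Big(\sum_{i=2}^dt^i-\sum_{i=1}^{d-1}t^{-i}\Big),\]
so $\F=(-1)^{d-1}[d]_t^{-3}$. The coefficient is therefore $[d]_t^{-3}$ if $2k$ divides $3(k^2-1)+(k-1)\xi^2$, and zero otherwise. As $\xi^2$ is odd, this is \eqref{EqLead} with all $\varsigma_j=1$. Varying $N$ modulo $k$ gives $\varsigma_j=1$.

Finally, for given $\beta$ there are $\#H^2(S,\ZZ)[d]$ classes $\xi$ with $d\xi=c_1(L)+\sum b_g\beta_g$, if there is one. Together with the factor in Proposition~\ref{PropQuot}, this gives $\#\Pic(S)[d]$.
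\end{proof}

\end{document}
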